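\documentclass[11pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\hl}{\hat\lambda}
\newcommand{\tA}{\tilde A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{thmh}{Main Theorem}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant graphs with arbitrary rotation number]{Invariant graphs with arbitrary rotation number and absolutely continuous spectrum}
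\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Schr\"odinger operator given by the second variation of the action along an invariant curve of a standard type twist map. For every $C^3$ curve with irrational rotation number, we prove that the absolutely continuous spectrum has upper density one at the edge of the spectrum. We also find the rotation numbers for which every analytic curve has purely absolutely continuous spectrum near the edge: they are exactly those satisfying Yoccoz's condition $\mathscr H$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper deals with the spectral type of the Hessian of the action along an invariant curve of a twist map. Let $\T:=\R/\Z$, let $f\in C^1(\T,\R)$ have zero mean, and let
$$\psi_f(x,r):=(x+r+f(x),\,r+f(x)),\qquad (x,r)\in\T\times\R .$$
The orbits of $\psi_f$ correspond to the critical sequences $(x_j)$ of the action $\sum_j\frac12(x_{j+1}-x_j)^2+F(x_j)$, where $F'=f$. The Hessian at such a sequence is $-\mathcal H$, with
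$$(\mathcal Hu)_j:=u_{j+1}+u_{j-1}-(2+f'(x_j))u_j,\qquad u\in\ell^2(\Z).$$

Avila, Khanin and Leguil \cite{AKL} studied $\mathcal H$ for orbits lying on an analytic invariant curve. Their Main Theorem asserts that, if the rotation number $\alpha$ is Brjuno, then $0$ is the right edge of the spectrum, and near this edge the spectrum is purely absolutely continuous and homogeneous. The proof relies on an analytic conjugacy between the dynamics on the curve and a rotation. By Yoccoz \cite{Y02}, such a conjugacy exists for all curves only when $\alpha$ belongs to a set $\mathscr H$, which is strictly smaller than the set of Brjuno numbers. So the argument of \cite{AKL} covers the case $\alpha\in\mathscr H$, but not the curves which cannot be linearized.

The other results that we know of do not apply to these curves either. Absolutely continuous spectrum was obtained for small potentials at all frequencies by Avila, Fayad and Krikorian \cite{AFK} in the analytic class, and by Argentieri and Fayad \cite{AF} in high finite regularity, but the base dynamics is then a rigid rotation. Over circle diffeomorphisms, Jitomirskaya and Koci\'c \cite{JK} discuss Avila's global theory for $\alpha\in\mathscr H$, and exclude eigenvalues for very Liouville $\alpha$.

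We show that the existence of absolutely continuous spectrum requires neither an arithmetic condition nor analyticity, and we find the exact condition for its purity.\\

\textbf{Main Theorem.} For every $C^3$ invariant graph with irrational rotation number $\alpha$, the energy $0$ is the right edge of the spectrum of $\mathcal H$, and the absolutely continuous spectrum has upper density one to the left of $0$. The spectrum is purely absolutely continuous near $0$ for all analytic invariant graphs with rotation number $\alpha$ if and only if $\alpha\in\mathscr H$.\\

Section \ref{s:main} contains the precise statement. In particular, the purity asserted in \cite{AKL} fails for some curves at every Brjuno number outside $\mathscr H$, whereas the absolutely continuous component is always present.

We never linearize the dynamics. The tangent vector to the curve is a positive solution at zero energy, and it turns $\mathcal H$ into the operator of a string with positive masses. At low energy, the transfer matrices of this string over a closest return time are bounded and almost constant at the scale of the return. This is enough to start an induction. To produce singular spectrum, we construct curves whose return maps are nearly parabolic at infinitely many scales. Their orbits consist of long, almost periodic stretches separated by short defects. We make the defects bind states whose energy depends on the phase, and we show that this forces a positive Lyapunov exponent.

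It was asked in \cite{AKL} whether the spectrum can be mixed in the presence of an invariant curve. In our examples both spectral types accumulate at the edge. For coexistence over rotations, see \cite{BK}.

\section{Circle diffeomorphisms and Schr\"odinger operators}

The letters $c,C$ denote positive constants, $x\asymp y$ means $cy\le x\le Cy$, and $\D(z,r)$ is the open disc of center $z$ and radius $r$. For a number $z$ we write $\|z\|:=\dist(z,\Z)$.

\subsection{Invariant graphs}
Suppose that $\psi_f$ preserves the graph of $\Gamma\colon\T\to\R$, and let $g:=\id+\Gamma+f$ be the induced circle map, identified with its lift. Then
\begin{equation}\label{e:HM}
\Gamma=\id-g^{-1},\qquad f=g+g^{-1}-2\,\id .
\end{equation}
If $\Gamma$ is $C^3$ or analytic, then $g$ is a diffeomorphism of the same class. Conversely, \eqref{e:HM} associates a twist map and an invariant graph with every orientation preserving circle diffeomorphism. We assume throughout that $g$ is $C^3$ with irrational rotation number $\alpha\in(0,1)$, and write $x_j:=g^j(x)$.

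For a sequence $a_j\asymp1$, let
\begin{equation}\label{e:form}
(\cL u)_j:=-u_{j+1}-u_{j-1}+(a_j+a_{j-1}^{-1})u_j,\qquad e_j:=a_j^{-1}(u_{j+1}-a_ju_j)^2 .
\end{equation}
Then $(\cL u,u)=\sum_je_j\ge0$ for real $u$. By \eqref{e:HM}, we have $-\mathcal H=\cL$ for $a_j=a(x_j)$ and $a=g'$. Replacing $g$ by its conjugate under a diffeomorphism with derivative proportional to $e^v$ amounts to keeping $g$ and taking
\begin{equation}\label{e:v}
a=g'\,e^{v\circ g-v}.
\end{equation}

\subsection{The cocycle and the string}
If $\cL u=\lambda u$, the vectors $\xi_j:=(u_j,\,u_j/a_{j-1}-u_{j-1})$ satisfy $\xi_j=A_j(x)\xi_0$, where $A_j$ is the $\mathrm{SL}(2)$-cocycle
$$A_j(x)=\diag(h_j,h_j^{-1})\prod_{i=j-1}^{0}U_+(r_i)U_-(\lambda m_i),\quad
U_+(r):=\begin{pmatrix}1&r\\0&1\end{pmatrix},\quad U_-(m):=\begin{pmatrix}1&0\\-m&1\end{pmatrix}.$$
Here $h_j:=a_0\cdots a_{j-1}$. We call $m_j:=h_j^2$ the \emph{masses} and $r_j:=(h_jh_{j+1})^{-1}$ the \emph{resistances}. Given a block length $q$, set
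$$M:=\sum_{j<q}m_j,\quad R:=\sum_{j<q}r_j,\quad \hat m_j:=\frac{m_j}M,\quad \hat r_j:=\frac{r_j}R,\quad Z:=\diag(R^{1/2},R^{-1/2}).$$
Conjugation by $Z$ turns the above product into the \emph{normalized string} $\prod_i U_+(\hat r_i)U_-(\lambda MR\,\hat m_i)$. For $j\le q$ and $\lambda MR$ bounded, it is bounded, and so are its derivatives with respect to the weights in the $\ell^1$ norm. If $(y_j,\dot y_j)$ is the image of $Z^{-1}\xi_0$ after $j$ steps, then
\begin{equation}\label{e:string}
\dot y_{j+1}=\dot y_j-\lambda MR\,\hat m_jy_j,\quad y_{j+1}=y_j+\hat r_j\dot y_{j+1},\quad u_j^2=MR\,\hat m_jy_j^2,\quad e_j=\hat r_j\dot y_{j+1}^2 .
\end{equation}

Since $g$ is minimal and uniquely ergodic, the spectrum does not depend on $x$, and the following facts hold for every $x$ (see also \cite{Dam}). The spectral measure is the sum of those of $\delta_0$ and $\delta_1$.
\begin{itemize}
\item[(S1)] On the set of energies for which the cocycle is bounded, the spectral measure is equivalent to Lebesgue measure \cite{GP,Si}.
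\item[(S2)] The Lyapunov exponent equals $\lim_j\frac1j\max_\T\log\|A_j\|$ \cite{Fu}. On an open interval where it is positive, the spectral measure is singular \cite{LS}.
\end{itemize}
We also use the Avalanche Principle \cite{GS}, in the form with no restriction on the number of factors \cite{DK}. Let $Y_1,\dots,Y_r\in\mathrm{SL}(2,\C)$, and define the \emph{losses} $d_i:=\log\|Y_i\|+\log\|Y_{i+1}\|-\log\|Y_{i+1}Y_i\|$. If $\log\|Y_i\|\ge t\ge C$ and $d_i\le t/2$ for all $i$, then
\begin{equation}\label{e:AP}
\log\|Y_r\cdots Y_1\|=\sum_i\log\|Y_i\|-\sum_id_i+O(re^{-t/2}).
\end{equation}

\subsection{Continued fractions and distortion}
Let $p_n/q_n$ be the convergents of $\alpha$, and let $\alpha_0=\alpha$, $\alpha_{n+1}=\{1/\alpha_n\}$. Set
$$P_n:=\alpha_n^{-1},\qquad t_n:=\log P_n,\qquad Q_n:=P_0\cdots P_{n-1},\qquad B_n:=Q_n\sum_{m\ge n}t_m/Q_m .$$
Then $Q_n=|q_{n-1}\alpha-p_{n-1}|^{-1}\in[q_n,2q_n]$ and $Q_{n+2}\ge2Q_n$. The number $\alpha$ is Brjuno if $B_0<\infty$. Given $m$, define
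\begin{equation}\label{e:Y}
Y_m=0,\qquad Y_{n+1}=\begin{cases}e^{Y_n}&\text{if }Y_n\le t_n,\\ P_n(Y_n-t_n+1)&\text{if }Y_n\ge t_n.\end{cases}
\end{equation}
Note that $Y_{n+1}\ge Y_n+1$. By definition, $\alpha\in\mathscr H$ if for every $m$ there is $n\ge m$ with $Y_n\ge B_n$. Yoccoz's theorem states that all analytic circle diffeomorphisms with rotation number $\alpha$ are analytically linearizable if and only if $\alpha\in\mathscr H$ \cite{Y02,EFK}.

Let $\ell_n(x):=|g^{q_{n-1}}(x)-x-p_{n-1}|$. The arcs from $x_j$ to $g^{q_{n-1}}(x_j)$, $0\le j<q_n$, have disjoint interiors, and every point is within $C\ell_n(x_j)$ of one of these $x_j$. By Denjoy's inequality and Yoccoz's estimates for $C^3$ diffeomorphisms (\cite{Y84}, see also \cite[\S2.3]{EFK}), there is $\vartheta\in(0,1)$ such that for $k\le n$, $0\le j\le q_n$ and $i=1,2$,
\begin{equation}\label{e:dist}
\ell_n\le C\vartheta^{n-k}\ell_k,\quad |\ell_n'|\le C\vartheta^n,\quad \ell_n\circ g^j\asymp(g^j)'\ell_n,\quad \ell_n^i\,|\partial^i\log(g^j)'|\le C\vartheta^{in}.
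\end{equation}
In particular, for $q=q_n$, and also when $a$ is given by \eqref{e:v},
\begin{equation}\label{e:weights}
\hat m_j\asymp\frac{\ell_n(x_j)^2}{\sum_{i<q}\ell_n(x_i)^2},\qquad \hat r_j\asymp\frac{\ell_n(x_j)^{-2}}{\sum_{i<q}\ell_n(x_i)^{-2}} .
\end{equation}

\section{Main Theorem}\label{s:main}

Given an invariant graph, let $\Sigma$ be the spectrum of $\mathcal H$, and let $\mathcal B$ be the set of energies $E=-\lambda$ at which the cocycle is bounded.

\begin{thmh}
Let $\alpha$ be irrational.
\begin{enumerate}
\item For every $C^3$ invariant graph with rotation number $\alpha$, we have $\max\Sigma=0$ and
$$\limsup_{\varepsilon\to0^+}\frac{|\mathcal B\cap[-\varepsilon,0]|}{\varepsilon}=1 .$$
For every phase, the spectral measure is equivalent to Lebesgue measure on $\mathcal B$.
\item If $\alpha\notin\mathscr H$, there is an analytic $f$ such that $\psi_f$ has an analytic invariant graph with rotation number $\alpha$ and the following properties.
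\begin{enumerate}
\item There are open intervals $I_i\subset(-1/i,0)$, $i\ge1$, which meet $\Sigma$ and on which the Lyapunov exponent is positive. For every phase, the spectral measure on $I_i$ is nonzero and purely singular.
\item $\liminf_{\varepsilon\to0^+}|\Sigma\cap[-\varepsilon,0]|/\varepsilon=0$.
\end{enumerate}
\item The spectral measures are purely absolutely continuous near $0$ for all analytic invariant graphs with rotation number $\alpha$ if and only if $\alpha\in\mathscr H$.
\end{enumerate}
\end{thmh}

Point (1) is proved in Section \ref{s:ac}. The diffeomorphism used in (2) is built in Section \ref{s:tower}, and its spectrum is studied in Section \ref{s:sing}.

\begin{remark}
$\bullet$ The ``if'' part of (3) is not new. For $\alpha\in\mathscr H$, Yoccoz's theorem provides the conjugacy needed in \cite{AKL}, and the result is theirs.

$\bullet$ By (2b), the upper density in (1) cannot be replaced by a lower density, even for analytic curves.
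\end{remark}

\section{Invariant curves \& bounded Schr\"odinger cocycles}\label{s:ac}

\subsection{Normalization at a deep level}
Fix $x_*\in\T$ and a large integer $p$. Take $M,R,Z$ with $q=q_p$, as functions of $x$, and set
$$\lambda_p:=\frac1{M(x_*)R(x_*)},\qquad\lambda=\hl\lambda_p,\qquad\tA_j(x):=Z(x_j)^{-1}A_j(x)Z(x).$$

\begin{lemma}\label{l:base}
We have $MR\asymp\lambda_p^{-1}\ge cq_p^2$ on $\T$. For bounded $\hl$, $0\le j\le q_p$ and $i=0,1,2$,
$$\ell_p^i\,\|\partial^i\tA_j\|\le C\vartheta^{ip},\qquad \tr\tA_{q_p}=2-\lambda MR+O(\hl^2+\vartheta^p).$$
\end{lemma}

\begin{proof}
By \eqref{e:dist}, for $i=1,2$ the $i$-th derivatives of $\log h_j$, $\log M$, $\log R$ and $\log R\circ g^j$ are $O(\vartheta^{ip}\ell_p^{-i})$. Since $h_{j+q}\asymp h_j$, we have $h_j^2M(x_j)=m_j+\dots+m_{j+q-1}\asymp M(x)$, and likewise $h_j^{-2}R(x_j)\asymp R(x)$. Hence $MR\asymp\lambda_p^{-1}$ everywhere. Cauchy--Schwarz gives $MR\ge cq^2$. Finally, $\tA_j$ is the normalized string multiplied on the left by $\diag(d_j,d_j^{-1})$, where $d_j^2=h_j^2R(x)/R(x_j)\asymp1$ and $d_q=1+O(\vartheta^p)$. The bounds follow, and the trace is obtained by expanding the string to first order in $\lambda$.
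\end{proof}

\subsection{Propagation to all levels}
Fix a small $c_0>0$ and any $\eta\in(0,1)$, and let $\hl\in[\eta c_0,c_0]$. In this section constants may depend on $\eta$, but not on $p$ or $n$. By Lemma \ref{l:base}, $|\tr\tA_{q_p}|\le2-c$ for large $p$. Set
$$\delta_n:=\vartheta^{n/20},\qquad\tau_n:=\delta_n^{1/10}.$$
We call $\hl$ \emph{resonant at level} $n>p$ if $\tA_{q_n}(x_*)$ turns the horizontal line by an angle less than $\tau_n$.

Let $J_n\ni x_*$ be the arc with endpoints $g^{q_{n-1}}(x_*)$ and $g^{q_n}(x_*)$. The first return time to $J_n$ is $q_n$ or $q_{n-1}$. An orbit segment of length at most $q_{n+1}$ makes a bounded number of returns of the second kind, and between two of them its visits to $J_n$ move monotonically.

Matrices act on the hyperbolic plane. As in \cite{FK,AFK}, we use the fixed point of an elliptic return matrix as an almost invariant section. Consider the properties:
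\begin{itemize}
\item[$(A_n)$] $\|\tA_j\|\le K$ on $\T$ for $0\le j\le q_n$;
\item[$(B_n)$] $\ell_n\|\partial\tA_{q_n}\|\le\delta_n$ and $\ell_n^2\|\partial^2\tA_{q_n}\|\le1$ on $J_n$;
\item[$(C_n)$] $\tA_{q_n}(x_*)$ is a rotation about a point $z_n$, by an angle at distance at least $c\tau_n$ from $2\pi\Z$, and $\dist(z_n,z_{n-1})\le C\delta_n^{4/5}$ if $n>p$.
\end{itemize}

\begin{prop}\label{p:ind}
There is $K$ such that the following holds for large $p$ and $n\ge p$. If $\hl$ is resonant at no level below $n$, then $(A_n)$ and $(B_n)$ hold. If it is not resonant at level $n$ either, then $(C_n)$ holds.
\end{prop}

\begin{proof}
Lemma \ref{l:base} gives the case $n=p$. Let $n>p$ and assume the three properties at the levels $p\le k<n$. For large $p$ all the $z_k$ are within distance $1$ of $z_p$. We use repeatedly the identity
\begin{equation}\label{e:comm}
\tA_i(x_j)\tA_j(x)=\tA_j(x_i)\tA_i(x).
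\end{equation}

\emph{Proof of $(A_n)$.} On $J_k$, both return matrices $\tA_{q_k}$ and $\tA_{q_{k-1}}$ have derivative $O(\delta_k/\ell_k)$. By \eqref{e:comm}, their values at $x_*$ commute up to $O(\delta_k)$. So $(C_k)$ implies that $\tA_{q_{k-1}}(x)$ moves $z_k$ by $O(\delta_k/\tau_k)$ for $x\in J_k$. Moreover, $\tA_{q_k}(x)$ is elliptic on $J_k$, and its fixed point has total variation $O(\delta_k/\tau_k)$. Hence the product along a monotone run of returns moves $z_k$ by $O(\delta_k/\tau_k)$, however long the run is. The same then holds for $\tA_j(x)$ whenever $x,x_j\in J_k$ and $j\le q_{k+1}$.

Now let $x,x_j\in J_k$ with $j\le q_n$. Cut the orbit segment at its first and last visits to $J_{k+1},\dots,J_{n-1}$, as far as there are any. For each $i\ge k$ we get at most two pieces, which go from $J_i$ to $J_i$ and have length at most $q_{i+1}$. Summing over $i$ gives
\begin{equation}\label{e:move}
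\dist(\tA_j(x)z_k,z_k)\le C\delta_k^{4/5}\qquad(x,x_j\in J_k,\ 0\le j\le q_n).
\end{equation}
For $k=p$ the right side is at most $1$. Every orbit enters $J_p$ within $q_p$ steps, so $(A_n)$ follows, with $K$ depending only on $z_p$ and on the bound of Lemma \ref{l:base}.

\emph{Proof of $(B_n)$.} For $x,j,k$ as in \eqref{e:move}, write $\tA_j(x)$ as a product of return matrices to $J_k$, taken at points $x_{j_i}$. The numbers $\ell_n(x)(g^{j_i})'(x)\asymp\ell_n(x_{j_i})$ have sum $O(\ell_k(x_*))$, and each of them is $O(\vartheta^{n-k}\ell_k(x_*))$. Suppose that the return matrices have first and second derivatives at most $\delta/\ell_k$ and $\delta'/\ell_k^2$. Leibniz's rule, $(A_n)$ and \eqref{e:dist} give
\begin{equation}\label{e:leib}
\ell_n\|\partial\tA_j\|(x)\le C\delta,\qquad \ell_n^2\|\partial^2\tA_j\|(x)\le C(\delta^2+\delta'\vartheta^{n-k}+\delta\vartheta^n).
\end{equation}
Since $g^{q_n}(J_n)\subset J_{n-1}$, the choice $k=p$ proves the second bound in $(B_n)$. It also proves the first one if $n\le2p$.

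If $n>2p$, let $k:=\lceil4n/5\rceil$ and $H:=\delta_k^{-3/5}$. Let $U$ be the arc of center $x_*$ and radius $H\ell_n(x_*)$. By \eqref{e:dist}, the arc of twice this radius lies in $J_k$, and $\ell_n\asymp\ell_n(x_*)$ on it. Thus \eqref{e:leib} gives $\ell_n^2\|\partial^2\tA_{q_n}\|\le C\delta_k^2$ on $U$. Any point of $U$ is of the form $x_j$ with $x\in J_n$ and $j<q_n$, and
$$\tA_{q_n}(x_j)=\tA_j(x_{q_n})\,\tA_{q_n}(x)\,\tA_j(x)^{-1}.$$
Here $\tA_j(x_{q_n})=\tA_j(x)+O(\delta_k)$ by \eqref{e:leib}. By \eqref{e:move}, $\tA_j(x)$ and $\tA_{q_n}(x)$ are $O(\delta_k^{4/5})$-close to rotations about $z_k$, and such rotations commute. Hence the oscillation of $\tA_{q_n}$ on $U$ is $O(\delta_k^{4/5})$. Interpolating between this bound and the second derivative, we get on $U$
$$\ell_n\|\partial\tA_{q_n}\|\le C\big(\delta_k^{4/5}/H+H\delta_k^2\big)\le C\delta_k^{7/5}\le C\delta_n^{28/25}\le\delta_n .$$

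\emph{Proof of $(C_n)$.} By $(B_n)$, $(B_{n-1})$ and \eqref{e:comm}, the matrix $\tA_{q_n}(x_*)$ commutes with $\tA_{q_{n-1}}(x_*)$ up to $O(\delta_n)$. It is therefore $O(\delta_n/\tau_n)$-close to a rotation about $z_{n-1}$. In the absence of resonance, the angle of this rotation is at least $c\tau_n$. So $\tA_{q_n}(x_*)$ is elliptic with a comparable angle, and its fixed point is within $C\delta_n/\tau_n^2$ of $z_{n-1}$.
\end{proof}

\subsection{Proof of point (1) of the Main Theorem}
Let $\theta_n(\hl)$ be a continuous argument of the vector $\tA_{q_n}(x_*)e$, where $e=(1,0)$. If $u$ is the corresponding solution, then $\theta_n$ is monotone, with
$$|\theta_n'|=\|\tA_{q_n}(x_*)e\|^{-2}\,\lambda_p\sum_{j<q_n}u_j^2 .$$
Each block of length $q_p$ changes lifted angles by a bounded amount as $\hl$ ranges over $[0,c_0]$. So $\theta_n$ has total variation $O(q_n/q_p)$.

By \eqref{e:string}, a block which starts at $x$ with normalized vector $\xi$ contributes $\asymp W_x(\xi):=\sum_j\hat m_jy_j^2$ to $\lambda_p\sum u_j^2$. The quadratic form $W_x$ is nonnegative, $W_x(e)\ge1/2$ because $c_0$ is small, and $W_x$ changes by $O(\vartheta^p)$ from one block to the next. The elliptic matrix $\tA_{q_p}(x)$ turns every line by at least $c$. Hence two consecutive blocks contribute at least $c\|\xi\|^2$, and the first block alone contributes at least $c$. Thus $|\theta_n'|\ge cq_n/q_p$ wherever $(A_n)$ holds.

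It follows that the set of $\hl$ whose first resonance is at level $n$ has measure $O(\tau_n)$. All other $\hl\in[\eta c_0,c_0]$ give a bounded cocycle, by Proposition \ref{p:ind}. Since $\sum_{n>p}\tau_n\to0$ and $\eta$ is arbitrary,
$$|\mathcal B\cap[-c_0\lambda_p,0]|/(c_0\lambda_p)\longrightarrow1\qquad(p\to\infty).$$
Now (S1) gives the spectral statement and shows that $0\in\Sigma$, while $\Sigma\subset(-\infty,0]$ by \eqref{e:form}.\qed

\section{Condition $\mathscr H$ \& nearly parabolic returns}\label{s:tower}

From now on $\alpha\notin\mathscr H$. We build $g$ by inverse renormalization. The method is due to Yoccoz \cite{Y02} (see also \cite{PM}), but we need more precise information than non-linearizability.

\subsection{One step of inverse renormalization}
Fix a small absolute constant $\varepsilon_0$. Let $\mathcal D(\Delta)$ be the set of holomorphic maps $F$ on $\{|\Im z|<\Delta\}$ which are real on $\R$, commute with $z\mapsto z+1$, and satisfy
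$$|F(z)-z-\rho(F)|+|F'(z)-1|\le\varepsilon_0e^{-2\pi(\Delta-|\Im z|)},$$
where $\rho(F)$ is the translation number. A real map commuting with $z+1$ and univalent on $\{|\Im z|<\Delta+C\}$ belongs to $\mathcal D(\Delta)$. Indeed, $F''/F'$ has zero mean, and by Koebe's theorem it is bounded at distance $1$ from the boundary, so it decays exponentially inside.

\begin{lemma}\label{l:glue}
There is an absolute constant $C_0\ge1$ with the following property. Let $P>1$, $\Delta\ge1$ and $s\ge100$ satisfy
\begin{equation}\label{e:feas}
\log\big(P(e^{2\pi s/P}-1)\big)\ge2\pi\Delta+C_0,
\end{equation}
and let $F\in\mathcal D(s)$ with $\rho(F)=P$. Then there are $G\in\mathcal D(\Delta)$ with $\rho(G)=1/P$ and an analytic diffeomorphism $\Pi$ of $\R$ with $\Pi\circ F=\Pi+1$ and $\Pi(\cdot+1)=G\circ\Pi$. Moreover, with absolute constants:
\begin{itemize}
\item[(a)] $\Pi$ is univalent on $\{|\Re\tau|<4P+s,\ |\Im\tau|<s/2\}$, where $|\Pi(\tau)-\tau/P|\le C$;
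\item[(b)] $G(z)-z=1/P+O(1/s)$ on $\R$;
\item[(c)] if $s=Pe^{-D}$ with $D\ge1$, then $G(z)-z\asymp(e^{-2D}+\|z-z_*\|^2)/s$ on $\R$, for some $z_*\in\R$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{The model.} Let $\varrho:=e^{-2\pi s/P}$ and $\zeta:=e^{2\pi i\tau/P}$. Define $\chi$ by $\chi(0)=0$ and
$$e^{2\pi i\chi(\tau)}=\frac{\zeta-\varrho}{1-\varrho\zeta}.$$
This is a M\"obius map between the cylinders $\C/P\Z$ and $\C/\Z$, completed by their ends. It sends $\pm is$ to the ends of $\C/\Z$. From $2\pi i(\chi-\tau/P)=\log\frac{1-\varrho/\zeta}{1-\varrho\zeta}$ we get $|\chi-\tau/P|\le C$ for $|\Im\tau|\le3s/4$, and
\begin{equation}\label{e:chi}
|\chi'|\le\frac1P+\frac1{\pi(s-|\Im\tau|)}\quad(|\Im\tau|<s),\qquad
\chi'=\frac{(1-\varrho)^2+4\varrho\cos^2\pi\chi}{P(1-\varrho^2)}\quad\text{on }\R .
\end{equation}
Consider the two boxes $\{\dist(\Re\tau,P\Z)\le20,\ |\Im\tau\mp s|\le20\}$. On the upper one, $|e^{2\pi i\chi}|\le C\varrho/(P(1-\varrho))$. By \eqref{e:feas} and symmetry, $\chi$ sends both boxes outside the annulus $\mathcal A:=\{|\Im z|<\Delta+C_1\}$, where $C_1$ is as large as we wish if $C_0$ is large.

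\emph{The surgery.} For $0\le\Re\tau\le P$ set
$$\Theta(\tau):=\tau+\max(0,\Re\tau-P+1)\,\big(F(\tau-P)-\tau\big),$$
and extend $\Theta$ by $\Theta(\tau+P)=F(\Theta(\tau))$. It is $C\varepsilon_0$-close to the identity in the Lipschitz norm on $\{|\Re\tau|\le3P,\ |\Im\tau|\le s-5\}$ and on $\{|\Re\tau|\le5P+s,\ |\Im\tau|\le3s/4\}$. Its Beltrami coefficient $\nu$ is $P$-periodic, vanishes unless $\Re\tau\in[-1,0]+P\Z$, and is $O(\varepsilon_0e^{-2\pi(s-|\Im\tau|)})$. The map $S:=\Theta^{-1}(\Theta+1)$ descends to $\C/P\Z$, preserves $\nu$, and equals $\tau+1$ where $\dist(\Re\tau,P\Z)\ge2$.

For $|\Im\tau|\ge s-10$, redefine $\nu:=0$ and $S(\tau):=\tau+1$. Outside the boxes, $S$ is still an injective quasiconformal map which preserves $\nu$, and it omits $\pm is$. So $\chi S\chi^{-1}$ embeds $\mathcal A$ in $\C/\Z$ and preserves $\chi_*\nu$.

By \eqref{e:chi}, the $L^1$ and $L^\infty$ norms of $\chi_*\nu$ on $\C/\Z$ are $O(\varepsilon_0)$. Solve the Beltrami equation by the usual Neumann series \cite{Ah}, with the Cauchy kernel $\cot\pi z$. This gives a real-symmetric quasiconformal homeomorphism $\Omega$ of $\C/\Z$ with coefficient $\chi_*\nu$ and $|\Omega-\id|\le C\varepsilon_0$. Take the lifts of
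$$G:=\Omega\chi S\chi^{-1}\Omega^{-1},\qquad\Pi:=\Omega\chi\Theta^{-1}.$$
Both maps are holomorphic and satisfy the stated relations, which force $\rho(G)=1/P$. The map $G$ is univalent for $|\Im z|<\Delta+C_1-1$, so it lies in $\mathcal D(\Delta)$.

\emph{The estimates.} On the rectangle in (a) we have $\Pi=\chi+O(\varepsilon_0)$, which proves (a). Since $G(\Pi(\tau))-\Pi(\tau)=\Pi(\tau+1)-\Pi(\tau)$, Cauchy's estimate gives (b).

In case (c), \eqref{e:chi} reads $\chi'\asymp(e^{-2D}+\|\chi-\frac12\|^2)/s$. It suffices to check that $\Pi'\asymp\chi'$ on $[0,P+2]$, and to take $z_*=\Pi(P/2)$. Where $\|\chi\|\le1/4$, this follows from Cauchy's estimate $|\Pi'-\chi'|\le C\varepsilon_0/s$. Elsewhere $\Theta=\id$, and by \eqref{e:chi} the map $\Omega$ is conformal on $\D(\chi(\tau),1/8)$, so that $\Omega'=1+O(\varepsilon_0)$.
\end{proof}

\subsection{Choice of the widths}
We call a sequence $(\Delta_n,D_n,N_n)_{n\ge n_0}$ \emph{admissible} if $N_{n_0}=2\Delta_{n_0}$ and each level $n$ is of one of two kinds.
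\begin{itemize}
\item \emph{Regular}: $t_n\le50\Delta_n$. Then $D_n=0$,
$$\Delta_{n+1}=P_n(\Delta_n+C_0-t_n/100),\qquad N_{n+1}=P_nN_n .$$
\item \emph{Special}: $t_n>50\Delta_n$. Then $40\Delta_n\le D_n\le t_n-10\Delta_n$,
$$\Delta_{n+1}=P_ne^{-D_n},\qquad N_{n+1}=(N_n+D_n)\Delta_n\Delta_{n+1}.$$
\end{itemize}
Here $\Delta_n$ will be the width of analyticity of the $n$-th return map, and $D_n$ will measure how close it is to being parabolic. The number $N_n$ will bound the degree of the trigonometric polynomials needed to perturb at that scale.

We fix a large $\Delta_{n_0}$. The following facts are immediate from the definition. Condition \eqref{e:feas} holds for $(P,\Delta,s)=(P_n,\Delta_n,\Delta_{n+1})$. We have $\Delta_{n+1}\ge P_n^{1/2}\Delta_n$ at regular levels and $\Delta_{n+1}\ge e^{10\Delta_n}$ at special ones. So $\Delta_{n+2}\ge\sqrt2\Delta_n$ and $\prod(1+C_0/\Delta_n)\le2$. By induction,
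\begin{equation}\label{e:N}
\Delta_n\le N_n,\qquad\log(Q_n/Q_{n_0})\le N_n .
\end{equation}
The ratio $N_n/Q_n$ is unchanged at regular levels and is at least halved at special ones. Finally, summing the recursion for $\Delta_i/Q_i$ over a run of regular levels which starts at $m$, we get
\begin{equation}\label{e:run}
\textstyle\sum_it_i/Q_i\le200\Delta_m/Q_m .
\end{equation}

\begin{lemma}\label{l:arith}
There are an admissible sequence and an infinite set $\cN$ of special levels such that, for every $K$,
\begin{equation}\label{e:good}
e^{KN_n}\Big(e^{-D_n}+\sum_{m>n}D_m/Q_m\Big)\longrightarrow0\qquad(n\to\infty,\ n\in\cN).
\end{equation}
\end{lemma}

\begin{proof}
As $\alpha\notin\mathscr H$, some sequence \eqref{e:Y} satisfies $Y_n<B_n\le\infty$ for all $n$. Choose $n_0$ with $Y_{n_0}\ge400\Delta_{n_0}$. Let $(\Delta^0_n,D_n^0,N^0_n)$ be the admissible sequence with $D_n^0=t_n-10\Delta_n^0$ at all special levels. By induction, any admissible sequence with the same initial values has $\Delta_n\ge\Delta_n^0$ and $N_n\ge N_n^0$.

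\emph{The ratio $B_n/N_n^0$ is unbounded.} At a regular level, $Y_n/\Delta_n^0$ is divided by at most $1+C_0/\Delta_n^0$, provided it is at least $200$. At a special level we then have $Y_{n+1}\ge e^{50\Delta_n^0}=(\Delta_{n+1}^0)^5$. So $Y_n\ge200\Delta_n^0$ for all $n$, and by \eqref{e:run} there are infinitely many special levels. Suppose that $B_n\le CN_n^0$ for all $n$. Then $D_n^0\le t_n\le CN_n^0$, so $N_n^0/(\Delta_n^0)^2$ is eventually nonincreasing. This contradicts $B_{n+1}>(\Delta_{n+1}^0)^5$ at the special levels.

\emph{Case 1: $(t_n-\log B_{n+1})/N_n^0\to+\infty$ along a subsequence.} Along it, $n$ is special and $D_n^0/N_n^0\to\infty$. Moreover $\sum_{m>n}D_m^0/Q_m\le e^{-t_n}B_{n+1}$. So \eqref{e:good} holds.

\emph{Case 2: $B_{n+1}\ge e^{t_n-K_0N_n^0}$ for all $n$ and some $K_0$.} Let $K\ge2K_0+210$. Follow the sequence above up to a level $m$ with $B_m>4KN_m$. From there on, use
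$$D_n=\min(t_n-10\Delta_n,\,KN_n)$$
at the special levels. We claim that $D_n=KN_n$ for some $n$. Otherwise $t_n\le(K+10)N_n$ at all special levels $n\ge m$. Together with \eqref{e:run} and the halving of $N_n/Q_n$, this gives $B_m\le2(K+210)N_m\le4KN_m$, a contradiction.

Put the first such $n$ in $\cN$. We have
$$N_{n+1}\le(K+1)N_n^2\Delta_{n+1},\qquad B_{n+1}\ge e^{KN_n/2}\Delta_{n+1},$$
so $B_{n+1}>4(K+1)N_{n+1}$. We can therefore repeat the procedure from level $n+1$ with $K+1$ in place of $K$, and so on. At the level $n$ where the parameter $K$ was last used, $D_n=KN_n$ and
$$\sum_{m>n}\frac{D_m}{Q_m}\le\sum_{i\ge0}\frac{K+1+i}{2^i}\,\frac{N_{n+1}}{Q_{n+1}}\le CK^2N_n^2e^{-KN_n}.$$
Since $K\to\infty$ along $\cN$, \eqref{e:good} holds.
\end{proof}

\subsection{The diffeomorphism and its complex charts}
Fix the sequence of Lemma \ref{l:arith}. Start at a level $m$ with the translation $G_m$ by $\alpha_m$, and apply Lemma \ref{l:glue} to $F_n:=G_{n+1}+\lfloor P_n\rfloor$ for $n=m-1,\dots,n_0$. Let $m\to\infty$ and extract a diagonal subsequence by Montel's theorem. We obtain $G_n\in\mathcal D(\Delta_n)$ with $\rho(G_n)=\alpha_n$, and maps $\Pi_n$, which satisfy the conclusions of the lemma for all $n\ge n_0$. For $n<n_0$, define $\Pi_n$ and $G_n$ by the same two relations, using any analytic identification of $\R/F_n$ with $\T$. We set $g:=G_0$.

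Let $\cV$ be the Banach space of bounded holomorphic $1$-periodic functions on $\{|\Im z|<1\}$ which are real on $\R$. Fix a thin strip about $\R$ on which the function \eqref{e:v} is holomorphic and nonzero for all $v\in\cV$.

\begin{lemma}\label{l:chart}
For large $m$, every $x\in\R$ is the center $X(0)$ of a \emph{chart of level $m$}, that is, a real-symmetric map $X$ on $\D(0,c\Delta_m)$ such that:
\begin{itemize}
\item[(a)] for $|j|\le e^{\Delta_m}Q_m$, the map $g^jX$ is univalent with values in the thin strip;
\item[(b)] $X$ conjugates $z+1$ to $(g^{q_{m-1}}-p_{m-1})^{\pm1}$, and $G_m(\cdot+z_0)-z_0$ to $(g^{q_m}-p_m)^{\mp1}$, for some real $z_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We prove the following by descending induction on $n\in[n_0,m]$. Every real point is $X_n(0)$ for a map $X_n$ on $\D(0,\Delta_m/8)$ such that, for $|j|\le j_n$, the map $G_n^jX_n$ is univalent and stays within $\rho_n\le\Delta_n/2$ of its value at $0$. For $n=m$ take a translation, with $j_m=2e^{\Delta_m}$ and $\rho_m=\Delta_m/4$.

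Up to an integer, a point at level $n$ is $\Pi_n(\tau)$ with $\tau\in[0,P_n+1]$. Take $X_{n+1}(0)=\tau$ and $X_n:=\Pi_nX_{n+1}$. With $i=\lfloor j/P_n\rfloor$,
$$G_n^jX_n=\Pi_n(F_n^{-i}X_{n+1}+j)+i,\qquad F_n^{-i}(\tau)+j\in[-1,2P_n+2].$$
By Lemma \ref{l:glue}(a), we may take $j_n=P_n(j_{n+1}-2)$ and $\rho_n=\rho_{n+1}/P_n+C$. As $\Delta_{n+1}/P_n\le\Delta_n+C_0$ and $\sum1/\Delta_n$ is small, the bound $\rho_n\le\Delta_n/2$ persists.

For the finitely many $n<n_0$ the same formula applies after shrinking the disc by a fixed factor, by the Schwarz lemma. We end with $j_0\ge(j_m-8)Q_m$, which gives (a). Each $\Pi_n$ conjugates the $\Z^2$-actions at consecutive levels, and comparing translation numbers gives (b).
\end{proof}

Extend $\ell_m=\pm(g^{q_{m-1}}-\id-p_{m-1})$ holomorphically. By Koebe's theorem, on half of the disc of a chart we have
\begin{equation}\label{e:koebe}
(g^jX)''/(g^jX)'=O(1/\Delta_m),\qquad\ell_m\circ g^jX=(g^jX)'\,(1+O(1/\Delta_m)).
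\end{equation}
In particular, $\ell_{m+1}/\ell_m$ is given in a chart by the displacement of $G_m$, up to a factor $1+O(1/\Delta_m)$. By Lemma \ref{l:glue}(b) and (c),
\begin{equation}\label{e:ratio}
ce^{-D_m}/P_m\le\ell_{m+1}/\ell_m\le Ce^{D_m}/P_m\le C\Delta_m/\Delta_{m+1}.
\end{equation}
At a regular level this ratio is $(1+O(1/\Delta_m))/P_m$. At a special level it is at least $c/\Delta_{m+1}$ on a definite proportion of each arc $X([0,1])$. With the definition of $N_m$ and \eqref{e:N}, we deduce that
\begin{equation}\label{e:mesh}
\sum_{j<q_m}\ell_m(x_j)^2\asymp\int_\T\ell_m\ge c/N_m,\qquad\ell_m\ge e^{-CN_m}.
\end{equation}

Let $\phi_m$ solve $\phi_m'=\ell_m\circ\phi_m$ with $\phi_m(0)=0$. It identifies $\T$ with a circle of length $\int_\T1/\ell_m\asymp Q_m$. Its complexification is the \emph{cylinder of level $m$}. By \eqref{e:koebe}, the vector field $\ell_m$ equals $1+O(1/\Delta_m)$ in each coordinate $g^jX$. After reducing $c$, this gives:
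\begin{itemize}
\item[(P1)] $\phi_m$ and $g_{m,j}:=\phi_m^{-1}g^j\phi_m$ extend holomorphically to $\{|\Im\theta|<c\Delta_m\}$, with $g_{m,j}'=1+O(1/\Delta_m)$, for $|j|\le e^{\Delta_m}Q_m$;
\item[(P2)] $\Xi_m:=\phi_m^{-1}\phi_{m+1}$ extends holomorphically to $\{|\Im\theta|<c\Delta_{m+1}\}$, with $\Re\Xi_m'\ge ce^{-D_m}/P_m$ and $|\Xi_m'|\le C\Delta_m/\Delta_{m+1}$.
\end{itemize}
Property (P2) follows from \eqref{e:ratio}, because $\phi_m$ and $\phi_{m+1}$ have small distortion on the discs involved. In particular, $g_{m,j}$ and $\Xi_m$ are injective on these cylinders.

\section{Nearly parabolic returns \& positive Lyapunov exponents}\label{s:sing}

We now consider the cocycle over $g$ given by $v\in\cV$ and $\lambda\in\R$. On the cylinder of level $m$, let $L_j(\theta):=\log\|A_j(\phi_m(\theta))\|$. This function is subharmonic and symmetric with respect to the real axis. We denote by $\mu_j$ its Riesz measure, normalized so that $\log|\theta|$ has mass one.

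\subsection{A criterion at a single scale}
The next proposition adapts the complex methods of \cite{SS,BJ} to a base which has no invariant complex circles. We propagate a bound on the Riesz mass, which plays the role of Avila's acceleration \cite{Av}. Fix $\varepsilon>0$ small, depending only on $g$, with $1/\varepsilon\in\Z$.

\begin{prop}\label{p:crit}
Given $K$, the following holds for all large $n\in\cN$. Let $\gamma\ge e^{-KN_n}$, $\Lambda:=e^{KN_n}\Delta_{n+1}$ and $H:=\varepsilon\Delta_{n+1}$. Suppose that on the cylinder of level $n+1$, for each real $\theta$ and each $0\le j\le2\varepsilon^{-3}Q_{n+1}$, there is a number $S$ with
\begin{equation}\label{e:crit}
|S-\gamma j|\le\varepsilon\gamma Q_{n+1},\qquad\sup_{\D(\theta,10H)}L_j\le S+\Lambda,\qquad\sup_{\D(\theta,H)}L_j\ge S-\Lambda .
\end{equation}
Then the Lyapunov exponent is at least $\gamma/2$.
\end{prop}

\begin{proof}
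For $m>n$ write $k=m-n$, $H_m:=\varepsilon^k\Delta_m$ and $T_m:=\varepsilon^{-k}$. Choose integers $b_m$ with $b_m\mid b_{m+1}$ and $1\le\varepsilon^{2k^2}b_m/Q_m\le2$. Since $\Delta_m$ grows geometrically, (P1) covers all times up to $3T_mb_m$. By (P2), $\Xi_m$ maps $\{|\Im\theta|\le10H_{m+1}\}$ into $\{|\Im\theta|\le H_m/4\}$. Set
$$\omega:=Ce^{KN_n},\qquad\eta_m:=\frac{\omega}{\gamma Q_m}\big(H_m+D_m+k^2+\log(\omega Q_m)\big).$$
We have $\Delta_m/Q_m\le2e^{-D_n}$ and $Q_{n+1}\ge e^{D_n}$. So \eqref{e:good} gives $\sum_{m>n}\eta_m=o(1)$ and $\Lambda=o(\gamma Q_{n+1})$. Define
\begin{align*}
\omega_{n+1}&=\omega,&\omega_{m+1}&=(1+3\varepsilon^k)\omega_m,\\
\gamma_{n+1}&=(1-\varepsilon)\gamma,&\gamma_{m+1}&=\gamma_m-(4\varepsilon^k+C\eta_m)\gamma .
\end{align*}
Then $\omega_m\le2\omega$ and $\gamma_m\ge3\gamma/4$ for all $m$.

At level $m$, write $b=b_m$ and $d:=L_b+L_b\circ g_{m,b}-L_{2b}$. We prove by induction that there is a cylinder $\mathcal C=\{|\Im\theta|<h\}$, with $h\in[H_m,2H_m]$, such that
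\begin{gather}
\mu_{ib}(\mathcal C)\le\omega_m\,ib\qquad(1\le i\le T_m),\label{e:Ia}\\
L_b\ge\gamma_mb-\cG,\qquad d\le\varepsilon^k\gamma b+\cG\qquad(|\Im\theta|\le H_m/2).\label{e:Ib}
\end{gather}
Here $\cG\ge0$ is the Green potential in $\mathcal C$ of $\mu:=(\mu_b+\mu_{2b})|_{\mathcal C}$. This suffices: the mean of $\cG$ on the real circle is at most $C\omega bH_m/Q_m=o(\gamma b)$, so $\max_\R L_b\ge\gamma b/2$, and (S2) applies.

\emph{Step 0: the level $n+1$.} By \eqref{e:crit}, the Riesz representation and Harnack's inequality, we have $\mu_j(\D(\theta,3H))\le C\Lambda$ and
$$L_j\ge S-C\Lambda-\int\log^+\frac{H}{2|\cdot-\zeta|}\,d\mu_j(\zeta)\qquad\text{on }\D(\theta,H).$$
Take $h=H$ and cover $\mathcal C$ by $CQ_{n+1}/H$ discs $\D(\theta,3H)$. This gives \eqref{e:Ia}. At heights at most $H/2$, the kernel above is bounded by the Green function of $\mathcal C$. This gives \eqref{e:Ib}.

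By subadditivity, \eqref{e:crit} also yields, at every level $m>n$,
\begin{equation}\label{e:shift}
L_j\le C\gamma Q_m\qquad(0\le j\le q_m,\ |\Im\theta|\le H_m).
\end{equation}
Assume now \eqref{e:Ia} and \eqref{e:Ib} at level $m$. Primes refer to level $m+1$.

\emph{Step 1: exceptional discs.} Let $r:=(\varepsilon^{k^2}e^{-D_m}/(\omega Q_m))^{C_2}$, with $C_2$ a large constant. Let $\mathcal E$ be the set of $\theta$ such that $\mu(\D(\theta,\rho))>(\rho/r)^{1/2}$ for some $\rho\le r$. By Vitali's lemma, $\mathcal E$ is covered by discs of radii $\rho_i$ with $\sum\rho_i^{1/2}\le C\omega br^{1/2}$. Outside $\mathcal E$ we have $\int\log^+(r/|\theta-\zeta|)\,d\mu(\zeta)\le2$.

Suppose that $|\Im\theta|\le H_m/4$ and that the points $\theta_j:=g_{m,j}(\theta)$, $0\le j<q_m$, avoid $\mathcal E$. Their real parts are $1/2$-separated. The Green function of the strip covering $\mathcal C$ is at most $\log(1+4h/|\theta-\zeta|)$, and it decays exponentially at scale $h$. Summing over $j$, we obtain
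$$\frac1{q_m}\sum_{j<q_m}\cG(\theta_j)\le2+\frac{C\omega b}{q_m}\Big(1+H_m+\log\frac1r\Big)\le C\eta_m\gamma b .$$
Apply \eqref{e:Ib} at a point $\theta_j$ where $\cG$ is at most this average. By \eqref{e:shift}, going back from $\theta_j$ to $\theta$ changes $L_b$ and $d$ by at most $C\gamma Q_m\le\varepsilon^k\gamma b$. Therefore
\begin{equation}\label{e:pt}
L_b(\theta)\ge\gamma_mb-(\varepsilon^k+C\eta_m)\gamma b\ge\frac{\gamma b}2,\qquad d(\theta)\le(2\varepsilon^k+C\eta_m)\gamma b\le\frac{\gamma b}4 .
\end{equation}

\emph{Step 2: two good circles.} Call $y\in[H',4H']$ \emph{bad} if $\Xi_mg_{m+1,j}(x+iy)\in\mathcal E$ for some real $x$ and some $0\le j<j_*:=2T'b'$. By (P2), the preimage under $\Xi_m$ of the $i$-th disc has diameter at most $r_i:=C\rho_iP_me^{D_m}$. By (P1), for each $j$ the heights which are bad because of this disc lie in an interval of length $2r_i$. The union of these intervals over $j$ has diameter at most $Cr_i+C$, since $g_{m+1,j}$ changes heights by a bounded amount. So the bad heights have measure at most
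$$C\sum_i\min(j_*r_i,\,r_i+1)\le C\sum_i\big(r_i+(j_*r_i)^{1/2}\big)\le\varepsilon^{-Ck^2}\omega Q_m^2P_me^{D_m}r^{1/2}.$$
As $H'\ge\varepsilon^{k+1}P_me^{-D_m}$, this is less than $H'$ for large $C_2$. We choose heights $y_1\in[H',2H']$ and $y_2\in[3H',4H']$ which are not bad.

\emph{Step 3: the level $m+1$.} On the circles $|\Im\theta|\in\{y_1,y_2\}$, \eqref{e:pt} holds along the orbit up to time $T'b'$. Thus \eqref{e:AP} applies to blocks of length $b$, with an error $O(e^{-\gamma b/4})$ per block. On these circles we get
$$L_{b'}\ge\gamma_{m+1}b',\qquad d'\le\gamma b/4+C(b'/b)e^{-\gamma b/4}\le\varepsilon^{k+1}\gamma b'.$$
The Riesz representation in $\mathcal C':=\{|\Im\theta|<y_1\}$ gives \eqref{e:Ib} at level $m+1$.

Let $j=ib'$ with $i\le T'$. Cover $[0,j]$ by windows of length $T_mb$, the last one possibly shorter, such that consecutive windows share exactly one block. Let $U$ be the sum of the log-norms of the products over the windows, and $U_0$ the same sum over the shared blocks. Both functions are subharmonic and symmetric. By \eqref{e:AP},
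$$L_j+U_0=U+O\big((j/b)e^{-\gamma b/4}\big)\qquad\text{on the good circles.}$$
The maps $\Xi_mg_{m+1,l}$ embed $\{|\Im\theta|<y_2\}$ in $\mathcal C$. By \eqref{e:Ia}, the Riesz mass of $U$ there is at most $\omega_mjT_m/(T_m-1)$.

For a symmetric subharmonic function, the integral over the circle of height $y>0$ has derivative equal to $\pi$ times the Riesz mass of $\{|\Im\theta|<y\}$. Comparing the increments between $y_1$ and $y_2$, we find
$$\mu_j(\mathcal C')\le\frac{T_m}{T_m-1}\,\omega_mj+C\,\frac{Q_{m+1}}{H'}\,\frac jb\,e^{-\gamma b/4}\le\omega_{m+1}j .$$
In the last step we used $Q_{m+1}/H'\le\varepsilon^{-k-1}e^{D_m}Q_m$ and $\gamma b\ge(D_m+k^2)/\eta_m$. This is \eqref{e:Ia} at level $m+1$.
\end{proof}

\subsection{Bound states carried by a defect}
Our aim is now to verify the criterion at a point of the spectrum.

\begin{prop}\label{p:create}
Let $v_0\in\cV$. There are $K$ and, for infinitely many $n\in\cN$, pairs $(v_n,\lambda^{(n)})\to(v_0,0)$ such that $\lambda^{(n)}>0$ is in the spectrum of the operator $\cL$ given by $v_n$, and the hypothesis of Proposition \ref{p:crit} holds at level $n$ for all pairs close enough to $(v_n,\lambda^{(n)})$.
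\end{prop}

The perturbations are provided by the following lemma.

\begin{lemma}\label{l:bump}
Let $X$ be a chart of level $m$, let $I\ni0$ be an interval of at most $q_m$ integers, and let $\eta,\sigma\in(0,1)$. For $j\in I$, let $f_j$ be supported in $[-\frac14,\frac14]$ and bounded in $C^2$, with $f_j=0$ unless $\ell_m(g^jX(0))\ge\sigma$. Then there is $w\in\cV$ with $|w|\le C$ on $\R$, $\|w\|_\cV\le e^{C/(\eta\sigma)}$, and
$$\|w\circ g^jX-f_j\|_{C^1([-1/2,1/2])}\le C\eta\qquad(j\in I).$$
\end{lemma}

\begin{proof}
The arcs $g^jX([-\frac12,\frac12])$ have disjoint interiors. Let $w_0=f_j\circ(g^jX)^{-1}$ on them, and $w_0=0$ elsewhere. With $\ell:=\max(\ell_m,\sigma)$, we have $|\partial^iw_0|\le C\ell^{-i}$ for $i\le2$, and $\ell(x)/\ell(y)\le1+|x-y|/\sigma$. Convolve $w_0$ at scale $\eta\sigma$ with a real Schwartz function of integral one and compactly supported Fourier transform. The result $w$ is a bounded trigonometric polynomial of degree $O(1/(\eta\sigma))$, and $|\partial^i(w-w_0)|\le C\eta\ell^{-i}$ for $i=0,1$.
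\end{proof}

\begin{proof}[Proof of Proposition \ref{p:create}]
Let $n\to\infty$ in $\cN$, along subsequences when needed. Constants may depend on $v_0$ and on the subsequence. Write $q,N,D,P$ for $q_n,N_n,D_n,P_n$, and $\Delta':=\Delta_{n+1}=Pe^{-D}$. Recall that $D/N\to\infty$.

Choose a chart $X$ of level $n$, translated and reflected if necessary, in which $g^q-p_n$ becomes a map $G$ with
\begin{equation}\label{e:G}
G(z)-z\asymp(e^{-2D}+\|z\|^2)/\Delta'\qquad(z\in\R).
\end{equation}
A $G$-orbit needs $\asymp P$ steps to cross a unit interval, and only $O(\Delta'/\rho)$ of them lie in $\{\|z\|\ge\rho\}$. Take $M,R,Z,\hat m_j,\hat r_j$ for $v_0$ at the point $X(0)$, and set
$$\hl:=\lambda MR,\qquad\cM(z):=Z^{-1}A_q(X(z))Z,\qquad\cT:=\tr\cM .$$
By \eqref{e:koebe}, $h_j(X(z))/h_j(X(0))=1+o(1)$ for $j\le q$ and bounded complex $z$. So $\cM$ is holomorphic and bounded for bounded $z$, $\hl$ and $v$. By \eqref{e:N} and \eqref{e:mesh}, the quantities $q$, $MR$, $\|Z\|$ and $\|A_j(X(z))\|$, $|j|\le Cq$, are all $e^{O(N)}$.

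For a small constant $\eta$, call $j\in[0,q)$ \emph{long} if $\ell_n(g^jX(0))\ge\eta/N$. There are at most $N/\eta$ long indices, and $N/q\to0$. By \eqref{e:weights} and \eqref{e:mesh},
\begin{equation}\label{e:long}
\sum_{j\text{ not long}}\hat m_j\le C\eta,\qquad\sum_{j\text{ long}}\hat r_j\le C\Big(\frac N{\eta q}\Big)^3=o(1).
\end{equation}
Thus a perturbation supported near the long sites changes the masses and hardly affects the resistances.

\medskip
\emph{Step 1: a band edge which moves with the phase.} We claim that there are $v_1$ with $\|v_1-v_0\|_\cV\le e^{-N}$ and a real $\hl_0\asymp1$ such that, for $v=v_1$,
\begin{equation}\label{e:edge}
\cT=-2,\qquad|\partial_z\cT|\ge\delta,\qquad|\partial_{\hl}\cT|\ge\delta\qquad\text{at }(0,\hl_0),\quad\text{with }\delta=e^{-O(N)}.
\end{equation}
For numbers $\beta_j\in[-1,1]$ to be chosen, consider
$$\cT^0(\hl,s):=\tr\prod_jU_+(\hat r_j)U_-(\hl e^{2s\beta_j}\hat m_j).$$
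These entire functions are locally uniformly bounded. Let $\cT^\infty$ denote a limit. The function $\cT^\infty(\cdot,0)$ has derivative $-1$ at $0$ and is $O(\exp(2|\hl|^{1/2}))$, so it takes the value $-2$ at some $\hl_*$. Antiperiodic eigenvalues of a string are positive, hence $\hl_*>0$ by Hurwitz's theorem.

Let $\cM_*$ be the limit of the string at $(\hl_*,0)$. Let $W$ and $W^\beta$ be the limits of $\sum\hat m_jy_j^2$ and $\sum\beta_j\hat m_jy_j^2$, as quadratic forms in the initial vector. The limit string at $(\hl_*+l,s)$ is
\begin{equation}\label{e:var}
\cM_*\exp\Big(\big(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\big)(lW+2s\hl_*W^\beta)+O(|l|^2+|s|^2)\Big).
\end{equation}
If $\cM_*e=-e$ and $e\ne0$, then $W(e)>0$. Otherwise, by \eqref{e:string}, $\dot y_j$ would be asymptotically constant, hence asymptotically zero by antiperiodicity, and the same would then follow for $y_j$.

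If $\cM_*\ne-\mathrm I$, then \eqref{e:var} shows that $\hl_*$ is a simple zero of $\cT^\infty+2$, and we take $\beta_j=0$. If $\cM_*=-\mathrm I$, then $W$ is positive definite, and
$$\cT^\infty+2=\det(lW+2s\hl_*W^\beta)+O(|l|^3+|s|^3).$$
In a basis which is orthonormal for $W$, the traceless part of each rank one form $y_j^2$ has norm comparable to its trace. Taking for $\beta_j$ the signs of one of the two coordinates of these traceless parts, we make $W^\beta$ not proportional to $W$. Then the double zero splits for small $s\ne0$.

In both cases we find a small disc $\mathcal U$ about $\hl_*$ and $s_0>0$ with the following properties. For $|s|\le2s_0$, the function $\cT^\infty+2$ has one or two zeros in $\mathcal U$ and none on $\partial\mathcal U$. For $s=s_0$ these zeros are simple.

Apply Lemma \ref{l:bump} with $\sigma=\eta/N$, with $f_j(z)=\beta_j+z$ near $0$ for long $j$, and with $f_j=0$ otherwise. For $v=v_0+sw$, up to a diagonal conjugation, the masses are multiplied by $e^{2sw(x_j)}$ and the resistances by $e^{-s(w(x_j)+w(x_{j+1}))}$. By \eqref{e:long}, at $z=0$ and locally uniformly in $(\hl,s)\in\C^2$,
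$$\cT=\cT^0+O(\eta)+o(1),\qquad\partial_z\cT=2s\hl\,\partial_{\hl}\cT^0+O(\eta)+o(1).$$
Fix $\eta$ small. Let $\Phi(s)$ be the product of $\partial_z\cT\cdot\partial_{\hl}\cT$ over the zeros of $\cT(0,\cdot)+2$ in $\mathcal U$. It is holomorphic and bounded for $|s|<2s_0$, and $|\Phi(s_0)|\ge c$. By Cartan's estimate, $\max_{[0,t]}|\Phi|\ge t^C$ for small $t$. Take $t=e^{-CN}$, so that $t\|w\|_\cV\le e^{-N}$. For real $s$ the zeros are real, and all the factors of $\Phi$ are bounded. This proves \eqref{e:edge}.

\medskip
\emph{Step 2: a bound state.} We may decrease $\delta$, keeping $\delta=e^{-O(N)}$. By \eqref{e:edge} and the implicit function theorem, there are $z^\circ=\pm\delta^{10}$ and $\hl_1=\hl_0+O(\delta^9)$ with
$$\cT(z^\circ,\hl_1)=-2,\qquad\cT(0,\hl_1)\le-2-\delta^{11}/2 .$$
We assume $z^\circ>0$; otherwise replace $(0,1)$ by $(-1,0)$ below. Let $\mathcal I$ be the interval $|\hl-\hl_1|\le\delta^{12}$. For $\hl\in\mathcal I$, the matrix $\cM(0)$ has spectral radius $e^{\gamma_0}$ with $\gamma_0\ge\delta^6$.

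Translation of $z$ by a bounded integer $r$ corresponds to a power of $g^{q_{n-1}}$. Hence
\begin{equation}\label{e:transl}
\cM(z+r)=E(G(z))\,\cM(z)\,E(z)^{-1},\qquad E\text{ holomorphic},\quad\|E\|\le e^{O(N)}.
\end{equation}
In particular $\cT(r,\hl)=\cT(0,\hl)+O(e^{-D})$. Let $\rho:=\delta^{50}$. For bounded complex $z$ with $\|z\|\le\rho$, the matrix $\cM(z)$ is hyperbolic with spectral radius $e^{\gamma_0(1+o(1))}$. Its eigenbasis, the inverse of that basis and their derivatives are bounded by $\delta^{-C}$. Near each integer, these matrices have a common expanded cone and a common contracted cone.

For real $\xi$ near $1/2$, let $z_i:=G^i(\xi)$. Let $i_0:=\lfloor cP\rfloor$ with $c$ small, so that $z_i\in(0,1)$ for $|i|\le i_0$. Let $\cL^\xi$ be the operator \eqref{e:form} with $a_j=a(g^jX(\xi))$ for $-i_0q\le j<i_0q$, the first and last blocks of length $q$ being repeated periodically. Both tails are hyperbolic. So in $\mathcal I$ the spectrum of $\cL^\xi$ consists of isolated simple eigenvalues.

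We show that one of them lies in the middle quarter of $\mathcal I$. Write $\cM(z^\circ)=-(\mathrm I+\mathsf N)$ at $\hl_1$, with $\mathsf N^2=0$. Since $\partial_z\cT=\tr((\mathrm I+\cM^{-1})\partial_z\cM)$, we have $\|\mathsf N\|\ge c\delta$. Choose a unit vector $e\in\ker\mathsf N$, and $e'$ with $\mathsf Ne'=e$ and $\|e'\|\le C/\delta$. Let $\kappa_i:=\kappa(\delta^7i)$ for a fixed smooth bump function $\kappa$, and
$$\zeta_i:=(-1)^i\big(\kappa_ie+(\kappa_{i+1}-\kappa_i)e'\big).$$
Then $\zeta_{i+1}-\cM(z^\circ)\zeta_i=\pm(\kappa_{i+2}-2\kappa_{i+1}+\kappa_i)e'=O(\delta^{13})$. By \eqref{e:G}, the orbit $z_i$ stays within $C\delta^{13}$ of $z^\circ$ during the $O(\delta^{-7})$ steps around its passage at $z^\circ$. Solve the equation exactly in each of these blocks, with normalized initial vectors $\zeta_i$. The resulting approximate eigenfunction shows that $\hl_1$ is within $e^{O(N)}\delta^{13}$ of the spectrum. The factor $e^{O(N)}$ does not depend on $\delta$, so this distance is at most $\delta^{12}/4$ once $\delta$ is decreased.

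\medskip
\emph{Step 3: its energy depends on the phase.} Let $u$ be a unit eigenfunction of $\cL^\xi$ with eigenvalue in $\mathcal I$, and let $\zeta_i$ now denote its normalized vector at the start of the $i$-th block. By \eqref{e:string}, at the $j$-th site of that block we have $\lambda u^2\le C\hat m_j\|\zeta_i\|^2$ and $e\le C\hat r_j\|\zeta_i\|^2$. Also by \eqref{e:string}, the sum of $\lambda u^2+e$ over the block is at least $c\|\zeta_i\|^2$. As $\sum e_j=\lambda$, we get $\sum\|\zeta_i\|^2\asymp\lambda$.

By the cone property, $\|\zeta_i\|$ decays at rate $\gamma_0/2$ once $\|z_i\|\le\rho$, up to a factor $\delta^{-C}$. So all but a fraction $o(1)$ of these sums is carried by $|i|\le i_1:=\delta^{-C}\Delta'$. By Bessel's inequality, $\cL^\xi$ has at most $Ci_1q$ eigenvalues in $\mathcal I$.

Take $\xi=1/2$, let $X'$ be a chart of level $n+1$ centered at $X(\xi)$, and define $\xi'$ by $X(\xi')=X'(1/2)$. Apply Lemma \ref{l:bump} to $X'$ and $I=[-i_0q,i_0q]$. We take $f_l(0)=1$ if $l=iq+j$ with $|i|\le i_1$ and $j$ long, and $f_l=0$ otherwise. By \eqref{e:G} we can take $\sigma=e^{-O(N)}/\Delta'$. So $\|w\|_\cV\le e^{\Lambda}$ for some $\Lambda=e^{O(N)}\Delta'$, which we choose larger than $Ci_1q$. Note that $\Lambda=o(\gamma_0P)$.

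Let $v=v_1+sw$ with $0\le s\le e^{-2\Lambda}$; this does not affect the preceding estimates. First order perturbation theory and a summation by parts give, for each eigenvalue in $\mathcal I$,
$$\frac{d\lambda}{ds}=\sum_{|j|<i_0q}w(x_j)\,(e_j+e_{j-1}-2\lambda u_j^2)+O(e^{-c\gamma_0P}).$$
By \eqref{e:long}, this is $(-2+O(\eta)+o(1))\lambda$ for $\cL^\xi$, and $(O(\eta)+o(1))\lambda$ for $\cL^{\xi'}$. For small $\eta$, the eigenvalue of $\cL^\xi$ found in Step 2 therefore moves at speed at least $\lambda/2$ relative to each eigenvalue of $\cL^{\xi'}$ in $\mathcal I$. There are at most $\Lambda$ of those. So for some $s$ it is at distance at least $e^{-3\Lambda}$ from the spectrum of $\cL^{\xi'}$. This value of $s$ defines $v_n$.

Truncating the eigenfunction at $\pm i_0q$, we find a point $\lambda^{(n)}$ of the spectrum of the true operator within $e^{-c\gamma_0P}$ of this eigenvalue. It is positive and tends to $0$, since $\hl\asymp1$. At $\lambda^{(n)}$, the resolvent of $\cL^{\xi'}$ has norm at most $e^{4\Lambda}$. By the Wronskian formula for the Green function, we conclude:
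\begin{itemize}
\item[$(*)$] the solutions of $\cL^{\xi'}u=\lambda^{(n)}u$ which decay at $+\infty$ and at $-\infty$ make an angle at least $e^{-5\Lambda}$ at the site $0$.
\end{itemize}

\emph{Step 4: verification of \eqref{e:crit}.} Fix a real $\theta$ on the cylinder of level $n+1$, and $j\le2\varepsilon^{-3}Q_{n+1}$. Write $\phi_{n+1}(\theta)=g^lX(z_0)$ with $z_0\in[0,1]$ and $0\le l\le2q$, and let $z_i:=G^i(z_0)$. A point $\theta'\in\D(\theta,10H)$ gives in the same way a complex orbit $z_i'$. By (P1) and \eqref{e:koebe},
$$|z_i'-z_i|\le C\Delta'(z_{i+1}-z_i).$$
Up to $O(N)$, the value $L_j(\theta')$ is the log-norm of the product of the $\cM(z_i')$ over $0\le i<j/q$.

For a range of indices, let $S$ be the sum of the logarithms of the spectral radii of $\cM(z_i)$ over those $i$ with $\|z_i\|\le\rho/2$. These indices form a bounded number of \emph{passages}, one near each integer. The remaining $O(\Delta'/\rho)$ factors are bounded. For the whole range,
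$$S=\gamma j+o(\gamma Q_{n+1}),\qquad\gamma:=\gamma_0/q=e^{-O(N)}.$$
During a passage, write $\cM(z_i')$ in the eigenbases of $\cM(z_i)$ and $\cM(z_{i+1})$. It becomes diagonal up to an error $\delta^{-C}(|z_i'-z_i|+|z_{i+1}-z_i|)$, and these errors add up to $O(\Lambda)$. By the cone property, the log-norm over a passage is $S+O(\Lambda)$. Hence, for every range and every $\theta'$, the log-norm is at most $S+O(\Lambda)$. This is the upper bound in \eqref{e:crit}.

For the lower bound, extend the range on both sides until $z_i$ crosses a half-integer, and cut it at all such crossings. We obtain a bounded number of products $Y_1,\dots,Y_r$, each containing one passage. Thus $\log\|Y_l\|=S_l+O(\Lambda)$, with $S_l\asymp\gamma_0P$.

For each $l$, there is a real $\theta'=\theta+O(1)$ for which the point between $Y_l$ and $Y_{l+1}$ lies in $\xi'+\Z$. By \eqref{e:transl} we may assume that it is $\xi'$, at a cost $O(N)$. Then $Y_{l+1}$ begins, and $Y_l$ ends, with $i_0$ blocks of $\cL^{\xi'}$. So the most contracted directions of $Y_{l+1}$ and $Y_l^{-1}$ are $e^{-c\gamma_0P}$-close to the two directions in $(*)$. It follows that the subharmonic function
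$$\log\|Y_{l+1}Y_l\|-S_l-S_{l+1}$$
is at least $-C\Lambda$ at this $\theta'$. It is at most $C\Lambda$ on $\D(\theta,10H)$, so its mean on $\D(\theta,H)$ is at least $-C\Lambda$.

Hence there is one point of $\D(\theta,H)$ at which all the losses are $O(\Lambda)$. There, \eqref{e:AP} gives $\log\|Y_r\cdots Y_1\|\ge\sum S_l-O(\Lambda)$. Removing the two added ends by means of the upper bound, we get $L_j\ge S-O(\Lambda)$ at this point.

So \eqref{e:crit} holds with room to spare if $K$ is large. It involves finitely many functions on a compact set, and therefore persists for nearby $(v,\lambda)$.
\end{proof}

\subsection{Proof of the Main Theorem}
Point (1) was proved in Section \ref{s:ac}. Point (3) follows from (2a) and, for $\alpha\in\mathscr H$, from \cite{Y02,AKL}.

\emph{Proof of (2a).} Let $\mathcal O_i$ be the interior of the set of $v\in\cV$ for which some open interval in $(0,1/i)$ meets the spectrum of $\cL$ and carries a positive Lyapunov exponent. The spectrum depends continuously on $v$. So Propositions \ref{p:crit} and \ref{p:create} show that $\mathcal O_i$ is dense. By Baire's theorem we can choose $v\in\bigcap_i\mathcal O_i$. Conjugate $g$ by the analytic diffeomorphism with derivative proportional to $e^v$, and define $f$ and the graph by \eqref{e:HM}. Now (S2) gives (2a).

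\emph{Proof of (2b).} Let $n\in\cN$ be large. Apply Lemma \ref{l:base} to the conjugated diffeomorphism, with $p=n+1$ and with $x_*$ corresponding to the point $z=0$ in \eqref{e:G}. During the first $q_p$ iterates, the points $z_i=G^i(0)$ cross $[0,1]$ once. By \eqref{e:weights}, the $i$-th block of length $q_n$ has mass and resistance comparable to $(z_{i+1}-z_i)^2$ and $(z_{i+1}-z_i)^{-2}$, up to factors independent of $i$.

By \eqref{e:G}, for each $\eta>0$ the blocks with $\|z_i\|\le\eta$ carry a fraction $O(\eta^3)+o(1)$ of the mass and a fraction $1-o(1)$ of the resistance. So the normalized string is $U_+(1-r)U_-(\hl)U_+(r)+o(1)$ for some $r\in[0,1]$, and its trace is $2-\hl+o(1)$. By \eqref{e:comm} and Lemma \ref{l:base}, we get $\tr\tA_{q_p}=2-\hl+o(1)$ on all of $\T$.

Fix $K>5$. For $5\le\hl\le K$ and $n$ large, the matrices $\tA_{q_p}$ are bounded, have trace at most $-5/2$, and change by $O(\vartheta^p)$ under $g^{q_p}$. The cocycle is then uniformly hyperbolic. Hence $\Sigma\cap[-K\lambda_p,-5\lambda_p]=\emptyset$. As $K$ is arbitrary, (2b) follows.\qed

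\section{Concluding remarks}

The existence of absolutely continuous spectrum at the edge thus depends only on the smoothness of the invariant curve, while its purity depends on the arithmetic of the rotation number. Several questions are left open.

We have not determined whether the spectrum in the intervals $I_i$ is pure point or singular continuous. When $\alpha$ is Brjuno, point spectrum for typical phases seems likely.

Our examples use the freedom to choose $f$. We do not know whether singular spectrum can accumulate at the edge for an analytic invariant curve of the Standard Map.

Finally, the $C^3$ assumption enters the proof of point (1) only through \eqref{e:dist}. The critical curves discussed in \cite{AKL} are expected to be less than $C^2$, and the method does not reach them.

\end{document}
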